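\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Lov\'asz Local Lemma with polylogarithmic slack]{Deterministic parallel algorithms for the Lov\'asz Local Lemma with polylogarithmic slack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lov\'asz Local Lemma (LLL) says that bad-events of probability at most $p$ and dependency at most $d$ can all be avoided if $epd \le 1$. For unbounded $d$, the deterministic algorithms of Chandrasekaran, Goyal \& Haeupler (2013) and Harris (2018, 2023) need the stronger condition $epd^{1+\epsilon} \le 1$. We show that if each bad-event depends on at most $w$ fair bits, then $2pdw^2 \le 1$ is enough. Given an efficient oracle for the probabilities of the bad-events under product distributions, our algorithm takes polynomial time for every $w$, and it is in NC when $w$ is polylogarithmic.

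The algorithm moves a fractional assignment along directions of negative curvature of a potential function, which exist because of a trace inequality. By running it on a resampling table, we also handle the condition $(1+\epsilon)epd \le 1$ with $\poly(N)\, d^{O(\log(dw)/\epsilon)}$ processors on instances of size $N$. The previous bound was $N^{O(\log d/\epsilon)}$.

As an application, we get an NC algorithm for $k$-SAT when each variable occurs in at most $2^{k-1}/k^2$ clauses. This is within a factor $O(k)$ of the point where such formulas can be unsatisfiable. Earlier deterministic algorithms, even sequential ones, allowed $2^{(1-\epsilon)k}$ occurrences.
\end{abstract}

\maketitle

\section{Introduction}

Many existence results in combinatorics amount to finding a vector $X \in \{0,1\}^n$ which avoids every member of a family $\cB$ of \emph{bad-events}. We call such a vector \emph{good}. Each bad-event $B$ is a boolean function $f_B$ of the variables in a nonempty set $Y_B \subseteq [n]$. We assume that $|Y_B| \le w$, so that the bad-events are $w$-juntas, and we write $B \sim B'$ when $Y_B$ and $Y_{B'}$ intersect. In particular $B \sim B$.

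Let $p$ be the largest probability of a bad-event under fair coins, let $d$ be the largest number of neighbors of a bad-event under $\sim$, and let $L$ be the largest number of sets $Y_B$ containing a common variable. Then $L \le d \le wL$. The Lov\'asz Local Lemma (LLL) \cite{el} states that a good vector exists if $epd \le 1$. The resampling algorithm of Moser \& Tardos \cite{mt} finds one in expected polynomial time.

No deterministic algorithm is known to match this. The usual way to remove the randomness is to list all ``witnesses'' of a long run of the resampling algorithm, and then to choose the random bits so that no witness occurs. The second step is a union bound over the whole instance. If the instance has size $N$ and slack $\Lambda = 1/(epd)$, the witnesses need about $\log N/\log \Lambda$ nodes, and listing them costs $N^{O(1+\log d/\log\Lambda)}$. This is polynomial when $d$ and $\Lambda>1$ are constants \cite{mt}, or when
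\begin{equation}
\label{old}
e p d^{1+\epsilon} \le 1
\end{equation}
for a constant $\epsilon>0$. The latter result is due to Chandrasekaran, Goyal \& Haeupler \cite{cgh}, who asked whether the slack can be removed. In this paper we replace the union bound by a local argument. The slack it needs is polynomial in $w$ and does not depend on $d$.

\subsection{Related derandomization approaches}
Three lines of work are closest to ours. The first gives NC algorithms under condition (\ref{old}) for wider and wider classes of bad-events. These are shallow decision trees in \cite{cgh} and conjunctions in Haeupler \& Harris \cite{hh}. Our starting point is the theorem of Harris \cite[Theorem 4.5]{harris18}, which covers $w$-juntas for polylogarithmic $w$, using an oracle for conditional probabilities and $N^{O(1/\epsilon)}$ processors. Harris \cite{harris23} later covered events computed by small automata, as well as Shearer's criterion with a similar slack in the exponent. To our knowledge, (\ref{old}) has not been weakened for unbounded $d$, even for sequential algorithms and CNF formulas. See Mishra \& Tsintsilidas \cite{mishra} for a recent account.

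Second, Harvey, Srivastava \& Vondr\'ak \cite{hsv} round a fractional assignment with the help of the independence polynomial. Like ours, their algorithm is deterministic and does not resample, but it does not run in polynomial time.

Third, our method comes from algorithmic discrepancy theory. Walks in the cube which hold certain constraints fixed go back to Bansal \cite{bansal} and Lovett \& Meka \cite{lm}. Levy, Ramadas \& Rothvoss \cite{lrr} made such walks deterministic, using exponential weights and a subspace of small curvature. The recent algorithms for the Kadison--Singer problem by Ezeunala \& Jiang \cite{ej}, Kathuria \cite{kat2}, and Jadbabaie, Saberi \& Sra \cite{jss} give each coordinate a concave reserve, which pays either for rounding it or for a direction of negative curvature. We borrow this design. Kathuria \cite{kat3} has also used such a walk to recover the discrepancy bound that the LLL gives for sparse set systems. In those problems the quantity being rounded is linear in the fractional assignment, whereas for us it is a polynomial of degree $w$. The new ingredients here are a moving budget for each variable and a trace argument for multilinear polynomials with nonnegative coefficients.

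\subsection{Our contributions and overview}
In Section~\ref{curv-sec} we give a subroutine which takes a symmetric matrix with many negative eigenvalues and finds, in NC, a direction of negative curvature that is spread over many coordinates.

In Section~\ref{walk-sec} we prove the main result (Theorem~\ref{main-thm} and Corollary~\ref{main-cor}). If $w\ge 3$ and
\begin{equation}
\label{new}
2 p L w^2 \le 1,
\end{equation}
then a good vector can be found in $\poly(w,\log N)$ time with $\poly(N)$ processors. Since $L \le d$, the slack $d^{\epsilon}$ in (\ref{old}) can be replaced by $w^2$. For polylogarithmic juntas this is an NC algorithm with polylogarithmic slack.

In Section~\ref{mt-sec} we apply this algorithm to the resampling table of Moser \& Tardos. The witnesses then need only about $\log(dw)/\log\Lambda$ nodes, so $N$ drops out of their size. Under (\ref{old}) we use $N^{O(1)}(dw)^{O(1/\epsilon)}$ processors. For polylogarithmic $w$, we get NC algorithms with any constant slack $\Lambda>1$ when $d \le 2^{\sqrt{\log N}}$, and with no slack at all when $d \le \log N/(\log\log N)^2$. Both were previously known only for constant $d$.

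In Section~\ref{app-sec} we apply these results to $k$-SAT and to hypergraph two-coloring.

The statement one would like is a deterministic polynomial-time algorithm under $epd \le 1$ for all $d$ and $w$. We do not prove it. For large $d$, condition (\ref{new}) is stronger than the LLL condition $epwL \le 1$ by a factor $O(w)$. There are also two costs in comparison with \cite[Theorem 4.5]{harris18}. Our parallel time is a much larger polynomial in $w$ and $\log N$, and we use the continuous oracle of that paper in place of its graded oracle.

\subsection{Notation and conventions}
We write $[n]=\{1,\dots,n\}$ and $N = n+|\cB|$, and we assume $w \le n$. We let $\cB_j$ be the set of bad-events $B$ with $j \in Y_B$, and $P(B)$ the probability of $B$ under fair coins. A variable with a larger range is represented by its bits, each of which counts toward $w$. Logarithms are natural, and $\|\cdot\|$ is the Euclidean norm or the corresponding operator norm.

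The bad-events are given by the sets $Y_B$ and by a \emph{continuous partial-expectations oracle} (PEO), as in \cite[Section 3.4]{harris18}. On input $B$ and a vector $q \in [0,1]^{Y_B}$ of dyadic rationals, the PEO returns the probability $P_q(B)$ of $B$ when the $X_j$ are independent Bernoulli-$q_j$ variables. It can be implemented in NC for conjunctions, for truth tables on $O(\log N)$ variables, and for read-once branching programs of polynomial size \cite{harris18}.

We work with a deterministic PRAM, and \emph{complexity $(C_1,C_2)$} means time $C_1$ on $C_2$ processors, where a call to the PEO counts as one step. Thus complexity $(\poly(w,\log N),\poly(N))$ gives an NC algorithm if $w=\polylog(N)$ and the PEO is in NC. It gives a polynomial-time algorithm for every $w$ if the PEO runs in polynomial time.

\section{Finding directions of negative curvature}
\label{curv-sec}

An eigenvector of a matrix may be concentrated on a single coordinate, in which case moving along it makes too little progress for a parallel algorithm. We get a well-spread vector by filtering a vector of random signs, and we derandomize the signs with the following result.

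\begin{theorem}[\cite{sivakumar}; see also \cite{harris23,gh}]
\label{automata}
Suppose we are given $a$ automata with at most $S$ states each, all of which read the signs $\sigma_1,\dots,\sigma_\nu$ in this order. The transitions may depend on the position. Let $\delta\in(0,1)$ and $I = a S\nu/\delta$. With complexity $(\polylog(I),\poly(I))$ we can construct a distribution $\cD$ on $\{-1,1\}^\nu$ with support size $\poly(I)$, such that the law of each automaton's final state under $\cD$ is within total variation distance $\delta$ of its law under uniform signs.
\end{theorem}

\begin{lemma}
\label{spread}
Let $H$ be a rational symmetric $\nu\times\nu$ matrix, and let $A \ge 1$ and $\phi\in(0,1]$ be rationals. Suppose that $\|H\| \le A$ and that at least $\phi\nu$ eigenvalues of $H$ are at most $-1/(2\nu)$. Then we can find $v \in [-1,1]^\nu$ with
$$
v^{\top} H v \le -\frac{c\,\phi}{\log(2A\nu/\phi)},
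$$
where $c>0$ is an absolute constant. The complexity is $(\polylog(I),\poly(I))$, where $I$ is $A/\phi$ plus the length of the input.
\end{lemma}

\begin{proof}
Set $\delta = \phi/(200A\nu)$ and $t = \lceil 16A\nu/\delta\rceil$. Writing $\mathrm{Id}$ for the identity matrix, define
$$
Z = \mathrm{Id} + \frac{1}{4A}\Bigl(H + \frac{\mathrm{Id}}{2\nu}\Bigr), \qquad M = (\mathrm{Id} + Z^t)^{-1}.
$$
Exact powering and inversion of rational matrices are in NC \cite{csanky,bcp}, so $M$ can be computed within the stated complexity.

The matrix $Z$ is positive definite, so each eigenvalue $\lambda$ of $H$ corresponds to an eigenvalue $g(\lambda)\in(0,1)$ of $M$. If $\lambda \le -1/(2\nu)$ then $g(\lambda)\ge 1/2$. If $\lambda \ge -1/(4\nu)$ then $g(\lambda) \le (1+\frac{1}{16A\nu})^{-t} \le \delta$. It follows that $\tr M^2 \ge \phi\nu/4$. Also, for any sign vector $\sigma$, the part of $u=M\sigma$ in the eigenspaces with $\lambda \ge -1/(4\nu)$ has squared norm at most $\delta^2\nu$. Hence
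\begin{equation}
\label{filter}
u^{\top} H u \le -\frac{\|u\|^2}{4\nu} + 2A\delta^2\nu \le -\frac{\|u\|^2}{4\nu} + \frac{\phi}{64}.
\end{equation}

Round the entries of $M$ toward zero to multiples of $\delta/\nu$, obtaining $\tilde M$, and let $\tilde u = \tilde M\sigma$. The rows of $M$ and $\tilde M$ have norm at most one, so $|u_i|,|\tilde u_i| \le \sqrt{\nu}$. We also have $|u_i-\tilde u_i|\le\delta$. Each $\tilde u_i$ is computed by an automaton with $O(\nu^2/\delta)$ states which keeps a running sum. Let $\cD$ be the distribution that Theorem~\ref{automata} gives for these automata.

The expectation of $u_i^2$ under $\cD$ is within $5\delta\nu \le \phi/40$ of its expectation under uniform signs. So $\bE_{\cD}\|u\|^2 \ge \tr M^2 - \phi\nu/40 \ge \phi\nu/5$. As $\|u\|^2 \le \nu$ always, we get
$$
P_{\cD}\bigl(\|u\|^2 \ge \phi\nu/8\bigr) \ge 3\phi/40.
$$
Next, let $\ell = 1+\lceil\sqrt{2\log(2/\delta)}\,\rceil$. By Hoeffding's inequality,
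$$
P_{\cD}(|u_i|>\ell) \le P_{\cD}(|\tilde u_i|>\ell-1) \le \delta + 2e^{-(\ell-1)^2/2} \le 2\delta .
$$
Since $2\delta\nu < 3\phi/40$, some $\sigma$ in the support of $\cD$ has both $\|u\|^2\ge\phi\nu/8$ and $\|u\|_\infty\le\ell$. We find it by testing the whole support in parallel, and we return $v = u/\ell$. By (\ref{filter}) we have $v^\top Hv \le -\phi/(64\ell^2)$.
\end{proof}

\section{Avoiding bad-events by a deterministic walk}
\label{walk-sec}

In this section we are given rationals $\lambda_1,\dots,\lambda_n\in(0,1)$ and $\beta>0$, each with $O(\log(N/\beta))$ bits, such that
\begin{equation}
\label{crit}
\sum_{B\in\cB_j} P(B)\prod_{l\in Y_B}(1+\lambda_l) \le \lambda_j^2 - 2\beta \qquad\text{for all } j\in[n].
\end{equation}
Note that $\beta<1/2$. The algorithm and its analysis have four parts.
\begin{enumerate}
\item Each undecided variable gets two real parameters, a bias and a budget. It also gets one constraint: the weight of the bad-events containing it must stay below its budget.
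\item We prove that a certain $2\times 2$ matrix attached to each variable has trace less than one.
\item Summing the traces shows that more than half of all directions have nonpositive curvature. The constraints use up only half of the directions, so some remain.
\item We move along these directions, and we fix a variable as soon as doing so cannot increase any weight.
\end{enumerate}

\subsection{States and the potential function}
A \emph{state} consists of a set $U\subseteq[n]$ of \emph{live} variables, a bit $X_j$ for each $j\notin U$, and a pair $(x_j,b_j)\in(0,1)\times(0,\infty)$ for each $j\in U$. We call $x_j$ the \emph{bias} and $b_j$ the \emph{budget} of $j$. The two values of a live variable receive the weights
$$
y_j(0) = 1-x_j+r_j, \qquad y_j(1) = x_j+r_j, \qquad\text{where } r_j = \sqrt{b_j\,x_j(1-x_j)}.
$$
For $j\notin U$ we set $y_j(X_j)=1$ and $y_j(1-X_j)=0$. The \emph{weight} of a bad-event $B$ and the \emph{load} of a variable $j$ are
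$$
\mu_B = \sum_{\xi\in\{0,1\}^{Y_B}} f_B(\xi)\prod_{l\in Y_B} y_l(\xi_l), \qquad W_j = \sum_{B\in\cB_j}\mu_B .
$$
Observe that $\mu_B$ is nondecreasing in each $y_l(a)$, and that $\mu_B=f_B(X)$ if $B$ has no live variable.

\begin{definition}
A state is \emph{admissible} if the following conditions hold:
\begin{enumerate}
\item[(A1)] $y_j(0)<1$ and $y_j(1)<1$ for all $j\in U$.
\item[(A2)] $W_j\le b_j-\beta$ for all $j\in U$.
\item[(A3)] $f_B(X)=0$ for every $B$ with $Y_B\cap U=\emptyset$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{range}
In an admissible state, every $j\in U$ has $\beta\le b_j<1$ and $\beta/2<r_j<\min(x_j,1-x_j)$.
\end{proposition}

\begin{proof}
Condition (A1) says that $r_j<\min(x_j,1-x_j)$. So $r_j^2<x_j(1-x_j)$, that is, $b_j<1$. Condition (A2) gives $b_j\ge\beta$. Finally $r_j^2 \ge \frac12 b_j\min(x_j,1-x_j) > \frac12\beta r_j$.
\end{proof}

We fix the parameters
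$$
K=\Bigl\lceil\frac{\log(4n^2)}{\beta}\Bigr\rceil,\qquad \rho=\frac{\beta}{72wK},\qquad \kappa=\frac{\beta^3}{24},
$$
and for $U\ne\emptyset$ we define the potential function
$$
\Phi = \log\sum_{j\in U}e^{K(W_j-b_j)} + \log\sum_{j\in U}\bigl(4-x_j^2-b_j^2\bigr).
$$
The first term enforces (A2), and the second measures progress.

Let $n'=|U|$, and let $z\in\mathbf R^{2n'}$ be the vector of all pairs $(x_j,b_j)$. We regard $\Phi$ as a function of $z$, keeping $U$ and the fixed bits unchanged, and we write $H$ for its Hessian at $z$.

\begin{lemma}
\label{smooth}
In an admissible state with $n'\ge1$ we have $\|H\|\le 2\rho^{-2}$. Moreover, for all $v\in[-1,1]^{2n'}$ and all real $t$ with $|t|\le\rho/2$,
\begin{equation}
\label{taylor}
\Bigl|\Phi(z+tv)-\Phi(z)-t\langle\nabla\Phi(z),v\rangle-\tfrac12t^2\,v^\top Hv\Bigr|\le 2(|t|/\rho)^3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $t$ be complex with $|t|\le\beta/(6w)$. By Proposition~\ref{range}, passing from $z$ to $z+tv$ multiplies each of $x_j$, $1-x_j$ and $b_j$ by a number within $1/(3w)$ of one. So $y_j(a)$ extends analytically to this disc, and its modulus grows by a factor at most $(1+\frac1{3w})^{3/2}$. Each $W_j$ is a polynomial of degree at most $w$ in the $y_l(a)$, with nonnegative coefficients, and $W_j<1$ at $t=0$ for $j\in U$. Hence $|W_j|\le e^{1/2}$ on the disc, and $W_j-b_j$ changes by at most $3$ there. By the Schwarz lemma, it changes by at most $18w|t|/\beta$.

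For $|t|\le\rho$, therefore, each term $e^{K(W_j-b_j)}$ is multiplied by a number within $e^{1/4}-1<0.3$ of one. Each term $4-x_j^2-b_j^2$ is at least $2$ and changes by at most $4\rho+2\rho^2$, so the same is true of it. Thus both sums in $\Phi$ are multiplied by numbers within $0.3$ of one. It follows that $\Phi(z+tv)-\Phi(z)$ is analytic and has modulus at most one for $|t|\le\rho$.

By Cauchy's estimate, its coefficient of $t^i$ has modulus at most $\rho^{-i}$. Summing over $i\ge3$ gives (\ref{taylor}). Taking $i=2$ and $v$ a unit vector gives the bound on $\|H\|$.
\end{proof}

\subsection{The local inequality}
Fix a live variable in an admissible state, and drop its index. Move the pair $(x,b)$ along a straight line with velocity $(\dot x,\dot b)$, and let dots denote derivatives along this line. For numbers $\pi_0,\pi_1\ge0$, define two quadratic forms in $(\dot x,\dot b)$ by
\begin{equation}
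\label{forms}
G=\sum_{a\in\{0,1\}}\pi_a\Bigl(\frac{\dot y(a)}{y(a)}\Bigr)^2,\qquad C=-\ddot r\sum_{a\in\{0,1\}}\frac{\pi_a}{y(a)} .
\end{equation}
We identify quadratic forms with their symmetric matrices. The next lemma is the reason for our choice of $r$.

\begin{lemma}
\label{local}
If $\pi_0+\pi_1>0$, then $C$ is positive definite and $\tr\bigl((G+C)^{-1}G\bigr)\le1-\kappa$.
\end{lemma}

\begin{proof}
The trace does not depend on the choice of linear coordinates. Let $F=x(1-x)$, so that $\dot F=(1-2x)\dot x$ and $\ddot F=-2\dot x^2$. We use the coordinates
$$
h_1=\frac12\Bigl(\frac{\dot b}{b}-\frac{\dot F}{F}\Bigr),\qquad h_2=\frac{\dot x}{\sqrt F}.
$$
Differentiating $2\log r=\log b+\log F$ twice gives
$$
\frac{\dot r}{r}=\frac12\Bigl(\frac{\dot b}b+\frac{\dot F}F\Bigr),\qquad
\frac{\ddot r}{r}=\Bigl(\frac{\dot r}{r}\Bigr)^2-\frac12\Bigl(\frac{\dot b^2}{b^2}+\frac{\dot F^2}{F^2}\Bigr)-\frac{\dot x^2}{F}=-(h_1^2+h_2^2).
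$$
So $C$ is $c$ times the identity, where $c=r\bigl(\frac{\pi_0}{y(0)}+\frac{\pi_1}{y(1)}\bigr)>0$. The first identity also gives
\begin{equation}
\label{ydot}
\dot y(0)=rh_1+\bigl(\sqrt b\,(1-2x)-\sqrt F\bigr)h_2,\qquad
\dot y(1)=rh_1+\bigl(\sqrt b\,(1-2x)+\sqrt F\bigr)h_2 .
\end{equation}

Let $g_1,g_2\ge0$ be the eigenvalues of $G/c$. The linear map (\ref{ydot}) has determinant $2r\sqrt F$. Using this and the AM--GM inequality, we get
$$
\det G=\frac{4r^2F\,\pi_0\pi_1}{y(0)^2y(1)^2},\qquad c^2\ge\frac{4r^2\pi_0\pi_1}{y(0)y(1)},
\qquad\text{and so}\qquad g_1g_2\le\frac{F}{y(0)y(1)} .
$$
Now $y(0)y(1)=F+r+r^2$, and this is less than one by (A1). Hence $1-g_1g_2\ge r$.

Since $r<1/2$ and $b<1$, each linear form in (\ref{ydot}) has squared norm at most $\frac14+\frac94=\frac52$. As $y(a)\ge r$, this gives $\tr G\le 5c/(2r^2)$. Thus $(1+g_1)(1+g_2)\le2+5/(2r^2)\le3/r^2$. By Proposition~\ref{range},
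$$
1-\tr\bigl((G+C)^{-1}G\bigr)=1-\frac{g_1}{1+g_1}-\frac{g_2}{1+g_2}=\frac{1-g_1g_2}{(1+g_1)(1+g_2)}\ge\frac{r^3}{3}\ge\kappa. \qedhere
$$
\end{proof}

\subsection{Counting directions of negative curvature}
We next add up the local inequalities. No assumption is needed on how the bad-events overlap.

\begin{lemma}
\label{global}
In an admissible state with $n'\ge1$, at least $\kappa n'$ eigenvalues of $H$ are at most $-1/(2n')$.
\end{lemma}

\begin{proof}
Move $z$ along a straight line with velocity $v=(v_j)_{j\in U}$, where $v_j=(\dot x_j,\dot b_j)$. Let $\alpha$ be the probability vector on $U$ with $\alpha_j$ proportional to $e^{K(W_j-b_j)}$ in the current state. The second term of $\Phi$ has second derivative at most $-2\|v\|^2/(4n')$. If $\dot W_j=\dot b_j$ for all $j\in U$, then the first term has second derivative $K\sum_j\alpha_j\ddot W_j$. By the min-max theorem, it is therefore enough to find a subspace of dimension at least $\kappa n'$ on which
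\begin{equation}
\label{goal}
\dot W_j=\dot b_j\ \text{ for all }j\in U\qquad\text{and}\qquad\sum_{j\in U}\alpha_j\ddot W_j\le0 .
\end{equation}

For each bad-event $B$ and each $\xi\in\{0,1\}^{Y_B}$, define
$$
\pi(B,\xi)=f_B(\xi)\Bigl(\sum_{j\in Y_B\cap U}\alpha_j\Bigr)\prod_{l\in Y_B}y_l(\xi_l)\ge0 .
$$
For $j\in U$, let $\pi_{j,a}$ be the sum of $\pi(B,\xi)$ over the pairs with $j\in Y_B$ and $\xi_j=a$, and let $\zeta_{j,a}=\dot y_j(a)/y_j(a)$. Note that $\ddot y_j(a)=\ddot r_j$. So the second derivative of the monomial $\prod_{l\in Y_B}y_l(\xi_l)$ is the monomial itself times
$$
\Bigl(\sum_{l\in Y_B\cap U}\zeta_{l,\xi_l}\Bigr)^2-\sum_{l\in Y_B\cap U}\Bigl(\zeta_{l,\xi_l}^2-\frac{\ddot r_l}{y_l(\xi_l)}\Bigr).
$$
Let $G_j,C_j$ be the forms (\ref{forms}) for the variable $j$ and the numbers $\pi_{j,0},\pi_{j,1}$. Summing over all monomials, we obtain $\sum_j\alpha_j\ddot W_j=Q(v)-D(v)$, where
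$$
Q(v)=\sum_{B,\xi}\pi(B,\xi)\Bigl(\sum_{l\in Y_B\cap U}\zeta_{l,\xi_l}\Bigr)^2,\qquad D(v)=\sum_{j\in U}(G_j+C_j)(v_j).
$$

The form $Q$ is positive semidefinite. Since each variable occurs at most once in each monomial, the $2\times2$ diagonal block of $Q$ at $j$ is exactly $G_j$. If $\pi_{j,0}=\pi_{j,1}=0$, then neither $Q$ nor $D$ involves $v_j$. Let $U'$ be the set of the other live variables, and view $Q$ and $D$ as matrices on their coordinates. Then $D$ is block diagonal and positive definite, and Lemma~\ref{local} gives
$$
\tr\bigl(D^{-1/2}QD^{-1/2}\bigr)=\sum_{j\in U'}\tr\bigl((G_j+C_j)^{-1}G_j\bigr)\le(1-\kappa)n' .
$$
The matrix $D^{-1/2}QD^{-1/2}$ is positive semidefinite, so at most $(1-\kappa)n'$ of its eigenvalues exceed one. Hence $Q(v)\le D(v)$ on a subspace of $\mathbf R^{2n'}$ of dimension at least $(1+\kappa)n'$. Imposing the $n'$ linear equations in (\ref{goal}) leaves dimension at least $\kappa n'$.
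\end{proof}

\subsection{The algorithm}
The walk is shown as Algorithm~\ref{walk}. Its parameters $\gamma$ and $\eta$ are chosen in the proof below.

\begin{algorithm}[H]
\begin{algorithmic}[1]
\State Set $U=[n]$, and set $x_j=1/2$ and $b_j=\lambda_j^2$ for all $j$.
\While{$U\ne\emptyset$}
\State Find $v\in[-1,1]^{2n'}$ with $v^\top Hv\le-\gamma$.
\State Replace $z$ by whichever of $z+\eta v$ and $z-\eta v$ has the smaller estimated value of $\Phi$.
\State For each $j\in U$ such that $y_j(a)\ge1$ for some $a$, set $X_j=a$ and remove $j$ from $U$.
\EndWhile
\State \Return $X$
\end{algorithmic}
\caption{The deterministic walk}
\label{walk}
\end{algorithm}

\begin{theorem}
\label{main-thm}
If condition (\ref{crit}) holds, then we can find a good vector with complexity
$$
\bigl(\poly(w,\log N,1/\beta),\ \poly(N,1/\beta)\bigr).
$$
\end{theorem}

\begin{proof}
We show that each iteration starts in an admissible state with $\Phi\le-K\beta$. In the initial state we have $y_j(0)=y_j(1)=(1+\lambda_j)/2<1$ and $\mu_B=P(B)\prod_{l\in Y_B}(1+\lambda_l)$. So (\ref{crit}) says that $W_j\le b_j-2\beta$. The state is therefore admissible, and $\Phi\le\log(4n^2)-2K\beta\le-K\beta$.

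Now consider an iteration which starts in such a state. We first explain how to evaluate $\Phi$ at points within $\ell_\infty$-distance $\rho$ of $z$. We have
$$
\mu_B=P_q(B)\prod_{l\in Y_B}\bigl(y_l(0)+y_l(1)\bigr),\qquad\text{where }q_l=\frac{y_l(1)}{y_l(0)+y_l(1)} .
$$
The product is at most $3^w$, and changing every $q_l$ by at most $\delta$ changes $P_q(B)$ by at most $w\delta$. An error of $\delta$ in every load changes $\Phi$ by at most $K\delta$. So one round of PEO calls, with $O(w+\log(N/\beta))$ bits per entry, determines $\Phi$ to any accuracy $1/\poly(N,1/\beta)$.

By (\ref{taylor}), the second difference $t^{-2}\bigl(\Phi(z+tv)+\Phi(z-tv)-2\Phi(z)\bigr)$ is within $4t/\rho^3$ of $v^\top Hv$ for $0<t\le\rho/2$. We apply this to the coordinate vectors and their pairwise sums. This yields a rational symmetric matrix $\tilde H$ which approximates $H$ to any accuracy $1/\poly(N,1/\beta)$.

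For a fine enough approximation, Lemmas~\ref{smooth} and~\ref{global} show that $\tilde H$ satisfies the hypotheses of Lemma~\ref{spread} with $\nu=2n'$, $A=3\rho^{-2}$ and $\phi=\kappa/2$. We round the resulting vector toward zero to a fixed dyadic grid of mesh $1/\poly(N,1/\beta)$. If the approximation and the grid are fine enough, at most half of the bound in Lemma~\ref{spread} is lost. So line 3 can be carried out for a number $\gamma\in(0,1)$ which is the same in all iterations and satisfies $1/\gamma=O(\beta^{-3}\log(N/\beta))$.

Let $\eta$ be a power of two with $\gamma\rho^3/16\le\eta\le\gamma\rho^3/8$. For one of the two signs the linear term in (\ref{taylor}) is nonpositive, and for that sign
$$
\Phi(z\pm\eta v)\le\Phi(z)-\gamma\eta^2/2+2(\eta/\rho)^3\le\Phi(z)-\gamma\eta^2/4 .
$$
We estimate both values to within $\gamma\eta^2/16$, so line 4 decreases $\Phi$ by at least $\gamma\eta^2/8$.

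Since $\eta\le\rho$, Proposition~\ref{range} shows that after line 4 we still have $0<x_j<1$ and $0<b_j<1+\rho$ for all $j\in U$. In particular each term $4-x_j^2-b_j^2$ is at least one, and the second term of $\Phi$ is nonnegative. The bound $\Phi\le-K\beta$ then gives
\begin{equation}
\label{after}
W_j\le b_j-\beta<1\qquad\text{for all }j\in U .
\end{equation}

The test in line 5 can be done exactly, since $y_j(1)\ge1$ if and only if $b_jx_j\ge1-x_j$, and symmetrically for $y_j(0)$. When a variable is fixed to $a$, the weight $y_j(a)\ge1$ drops to one and the other weight drops to zero. So no $\mu_B$ increases. Consequently (A2) is preserved, and $\Phi$ does not increase as long as $U$ stays nonempty. Condition (A1) holds for the variables which remain live. For (A3), suppose that $B$ loses its last live variables in line 5, and let $j$ be one of them. Before line 5 we had $\mu_B\le W_j<1$ by (\ref{after}). So afterwards $f_B(X)=\mu_B<1$, that is, $f_B(X)=0$. Thus the new state is admissible.

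Every admissible state with $U\ne\emptyset$ has $\Phi\ge-K$, because $W_j-b_j\ge-1$. Hence there are at most $1+8K/(\gamma\eta^2)=\poly(w,\log N,1/\beta)$ iterations. All steps $\eta v$ lie on one grid, so each coordinate of $z$ keeps $O(\log(N/\beta))$ bits, and each iteration has the stated complexity. At the end $U=\emptyset$, and $X$ is good by (A3).
\end{proof}

\begin{corollary}
\label{main-cor}
Let $w\ge3$, and suppose that $\sum_{B\in\cB_j}P(B)\le1/(2w^2)$ for all $j$. Then we can find a good vector with complexity $(\poly(w,\log N),\poly(N))$. In particular, this holds if $2pLw^2\le1$ or if $2pdw^2\le1$.
\end{corollary}

\begin{proof}
Take $\lambda_j=2/w$ and $\beta=1/(8w^2)$. The left side of (\ref{crit}) is at most $e^2/(2w^2)<3.7/w^2$, and the right side is $3.75/w^2$.
\end{proof}

\subsection{Comparison with the existential criterion}
The LLL itself gives a good vector whenever some $\lambda>0$ satisfies
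$$
\sum_{B\in\cB_j}P(B)(1+\lambda)^{|Y_B|}\le\lambda\qquad\text{for all }j ;
$$
see \cite[Section 2]{harris23}. Apart from the margin $\beta$, condition (\ref{crit}) differs from this in having $\lambda^2$ on the right. The useful values of $\lambda$ are of order $1/w$, which accounts for our loss of a factor $O(w)$. The square comes from the square root in $r_j$. The bound $g_1g_2\le F/(y(0)y(1))$ in Lemma~\ref{local} is an equality when $\pi_a$ is proportional to $y(a)$, and its right side tends to one as $b\to0$ for fixed $x$. So that lemma has essentially no room to spare.

\section{The Lov\'asz Local Lemma near its threshold}
\label{mt-sec}

We now use Corollary~\ref{main-cor} in place of the union bound in the derandomization of the Moser--Tardos algorithm. The witness structures and the way of truncating them follow \cite{mt,cgh,hh}. What changes is that we need only bound the weight of the witnesses through each single variable. We assume $d\ge2$ throughout this section.

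A \emph{resampling table} $R$ is an array of bits $R(j,0),R(j,1),\dots$ for each $j\in[n]$. Given a sequence $B_1,\dots,B_t$ of bad-events, let the $i^{\text{th}}$ term read each variable $j\in Y_{B_i}$ from the entry $R(j,c)$, where $c$ is the number of $i'<i$ with $j\in Y_{B_{i'}}$. The sequence is \emph{compatible} with $R$ if every term is true on the entries it reads. No entry is read twice, so a uniformly random table is compatible with probability $\prod_iP(B_i)\le p^t$.

A \emph{proper tree} is a rooted unordered tree with nodes labeled by bad-events, in which the labels of a child and its parent are related by $\sim$, and siblings have distinct labels. Let
$$
\hat d=\frac{d^d}{(d-1)^{d-1}} .
$$
The inequality $\log a\le(a-1/a)/2$ at $a=d/(d-1)$ shows that $\hat d\le d\,e^{1-1/(2d)}$.

\begin{proposition}
\label{count}
At most $t\hat d^{\,t}$ proper trees with $t$ nodes contain a given label $B$.
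\end{proposition}

\begin{proof}
Give a tree with $t$ nodes the weight $\hat d^{-t}$, and let $T=1/(d-1)$. We have
$$
(1+T)^d/\hat d=T\qquad\text{and}\qquad d(1+T)^{d-1}/\hat d=1 .
$$
By the first identity and induction on the height, the proper trees with a given root label have total weight at most $T\le1$.

Now consider the proper trees with a marked node which has label $B$ and depth $h$. The subtrees rooted at the marked node contribute weight at most $T$. Going upward, each of the $h$ ancestors has at most $d$ possible labels, and its children off the path have distinct labels from a set of size at most $d-1$. So each ancestor contributes a factor at most $d(1+T)^{d-1}/\hat d=1$. The total weight for each $h$ is thus at most one, and in a tree with $t$ nodes we have $0\le h<t$.
\end{proof}

For a proper tree $\tau$, list the labels of the non-root nodes from the deepest level upward, using a fixed order on $\cB$ within each level. Let $E_\tau$ be the event that this sequence is compatible with $R$. For an integer $s\ge2$, let $\mathcal T_s$ be the set of proper trees which have $t+1$ nodes for some $s\le t<2s$. The events $E_\tau$ for $\tau\in\mathcal T_s$ involve only the columns $0,\dots,2s$ of $R$.

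\begin{lemma}
\label{run}
Given a table $R$ on which $E_\tau$ is false for all $\tau\in\mathcal T_s$, we can find a good vector with complexity $(\poly(s,w,\log N),\poly(s,N))$.
\end{lemma}

\begin{proof}
Run the parallel Moser--Tardos algorithm on $R$, starting from $X_j=R(j,0)$. In each round, we choose a maximal set of true bad-events with pairwise disjoint variable sets, and we advance each of their variables to its next table entry. Such a set can be found in NC \cite{luby,abi}. It suffices to show that no bad-event is chosen in round $s+1$.

Suppose otherwise, and let $B_1,B_2,\dots$ be the events chosen in rounds $1,\dots,s+1$, listed round by round. This sequence is compatible with $R$. Write $i'\to i$ if $i'<i$ and $B_{i'}\sim B_i$. Let $I(i)$ be the set of indices with a directed path to $i$, including $i$ itself. An event chosen in round $h>1$ is a neighbor of an event chosen in round $h-1$: either it was already true in that round and we use maximality, or one of its variables has changed. So $|I(i)|\ge h$ if $B_i$ is chosen in round $h$.

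Let $i$ be the first index with $|I(i)|>s$. The sets $I(i')$ for $i'\to i$ have size at most $s$, and their union $I(i)\setminus\{i\}$ has size at least $s$. By adding these sets one at a time, we obtain a union $J$ of some of them with $s\le|J|<2s$. The set $J$ contains all predecessors of its elements, so the subsequence indexed by $J$ is compatible with $R$.

Define the depth of $i'\in J\cup\{i\}$ to be the length of the longest directed path from $i'$ to $i$ inside $J\cup\{i\}$. If $i'\to i''$ in this set, then $i'$ is strictly deeper than $i''$. So indices of equal depth have disjoint variable sets, and hence distinct labels. Moreover, sorting $J$ by decreasing depth keeps the order of any two events that share a variable, and so it preserves compatibility. Each index of depth $h+1$ points to an index of depth $h$, which we take as its parent. This gives a tree $\tau\in\mathcal T_s$ for which $E_\tau$ holds, a contradiction.
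\end{proof}

\begin{theorem}
\label{threshold}
Suppose that $epd\Lambda\le1$ for some $\Lambda\ge1$, and let
$$
s=2+\Bigl\lfloor\frac{C\log(dw)}{\log\Lambda+1/(2d)}\Bigr\rfloor
$$
for a sufficiently large absolute constant $C$. Then we can find a good vector with complexity $\bigl(\poly(s,w,\log N),\ N^{O(1)}d^{O(s)}\bigr)$.
\end{theorem}

\begin{proof}
Let $\theta=\log\Lambda+1/(2d)$, so that $p\hat d\le e^{-\theta}$. Form a new instance whose variables are the entries in columns $0,\dots,2s$ of $R$, and whose bad-events are the $E_\tau$ for $\tau\in\mathcal T_s$. Each of them depends on at most $w'=2sw$ variables.

If $E_\tau$ reads $R(j,c)$, then $\tau$ contains one of the at most $d$ labels in $\cB_j$. By Proposition~\ref{count}, the total probability of the events which read this entry is at most
$$
d\sum_{t=s}^{2s-1}(t+1)\hat d^{\,t+1}p^t\le2e\,s^2d^2e^{-\theta s}.
$$
This is at most $1/(2w'^2)$ provided that $e^{\theta s}\ge16e\,s^4d^2w^2$. We have $e^{\theta s}\ge(dw)^C$, while $\theta\ge1/(2d)$ gives $s\le4C(dw)^2$. As $dw\ge2$, the required inequality holds for large $C$.

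We can list $\mathcal T_s$ in parallel by trying every tree shape, every root label, and one of at most $d$ neighbors for each further node, and then discarding improper trees and duplicates. The new instance has size $N d^{O(s)}$. The terms of $E_\tau$ read disjoint entries, so a PEO query for $E_\tau$ is answered by multiplying the answers to fewer than $2s$ queries for $\cB$. Corollary~\ref{main-cor} now finds a table on which every $E_\tau$ is false, within the stated complexity. We finish by applying Lemma~\ref{run}.
\end{proof}

\begin{corollary}
\label{cases}
Let $\epsilon\in(0,1]$. We can find a good vector with the following complexities.
\begin{enumerate}
\item If $epd^{1+\epsilon}\le1$: $\bigl(\poly(w,\log N,1/\epsilon),\ N^{O(1)}(dw)^{O(1/\epsilon)}\bigr)$.
\item If $(1+\epsilon)epd\le1$: $\bigl(\poly(w,\log N,1/\epsilon),\ N^{O(1)}d^{O(\log(dw)/\epsilon)}\bigr)$.
\item If $epd\le1$: $\bigl(\poly(d,w,\log N),\ N^{O(1)}d^{O(d\log(dw))}\bigr)$.
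\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{threshold} with $\Lambda=d^\epsilon$, $\Lambda=1+\epsilon$ and $\Lambda=1$, respectively.
\end{proof}

In each case the exponent of $N$ is an absolute constant. Suppose that $w=\polylog(N)$, that $\epsilon$ is constant, and that the PEO is in NC. Then the first algorithm is in NC for all $d$, the second for $d\le2^{\sqrt{\log N}}$, and the third for $d\le\log N/(\log\log N)^2$.

\section{Applications of the LLL}
\label{app-sec}

\subsection{Bounded-occurrence satisfiability}
In a $k$-CNF formula, each clause has $k$ literals on distinct variables. Gebauer, Szab\'o \& Tardos \cite{gst} showed that the largest bound on the number of occurrences of a variable which guarantees satisfiability is $(2/e+o(1))2^k/k$. For unbounded $k$, the algorithms of \cite{cgh,hh,harris23} allow $2^{(1-\epsilon)k}$ occurrences for any constant $\epsilon>0$.

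\begin{theorem}
\label{sat}
Consider a $k$-CNF formula with $k\ge3$, where $k$ is part of the input.
\begin{enumerate}
\item If each variable occurs in at most $2^{k-1}/k^2$ clauses, then a satisfying assignment can be found in NC.
\item Let $\epsilon\in(0,1)$. If each clause shares variables with at most $(1-\epsilon)2^k/e$ clauses, itself included, then a satisfying assignment can be found in $\poly(k,\log N,1/\epsilon)$ time with $N^{O(1)}2^{O(k^2/\epsilon)}$ processors.
\end{enumerate}
\end{theorem}

\begin{proof}
The bad-events are the violations of the clauses, so $p=2^{-k}$ and $w=k$. The PEO is a product of $k$ numbers, which can be computed in NC.

For the first part, let $k_0\ge3$ be the least integer such that $2^{k_0-1}/k_0^2$ is at least the number of clauses. Then $k_0=O(\log N)$. If $k>k_0$, we keep only $k_0$ literals of each clause, and the hypothesis holds with $k_0$ in place of $k$. So we may assume $w=O(\log N)$, and Corollary~\ref{main-cor} applies.

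The second part is trivial if $d=1$. Otherwise it follows from Corollary~\ref{cases}(2), since $d\le2^k$.
\end{proof}

\subsection{Hypergraph two-coloring}
This was the original application of the LLL \cite{el}. The LLL shows that a $k$-uniform hypergraph of maximum degree at most $2^{k-1}/(ek)$ has a two-coloring with no monochromatic edge.

\begin{theorem}
There is an NC algorithm which, given a $k$-uniform hypergraph with $k\ge3$ and maximum degree at most $2^{k-2}/k^2$, finds a two-coloring with no monochromatic edge.
\end{theorem}

\begin{proof}
As in Theorem~\ref{sat}, we may shrink the edges so that $k=O(\log N)$ and the hypothesis still holds. The bad-event that an edge $Y$ is monochromatic has probability $2^{1-k}$, and its PEO is $\prod_{j\in Y}q_j+\prod_{j\in Y}(1-q_j)$. We have $2pLk^2\le1$, so Corollary~\ref{main-cor} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abi}
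Alon, N., Babai, L., Itai, A.: A fast and simple randomized parallel algorithm for the maximal independent set problem. Journal of Algorithms 7, pp. 567--583 (1986)

\bibitem{bansal}
Bansal, N.: Constructive algorithms for discrepancy minimization. Proceedings of the 51st IEEE Symposium on Foundations of Computer Science (FOCS), pp. 3--10 (2010)

\bibitem{bcp}
Borodin, A., Cook, S., Pippenger, N.: Parallel computation for well-endowed rings and space-bounded probabilistic machines. Information and Control 58, pp. 113--136 (1983)

\bibitem{cgh}
Chandrasekaran, K., Goyal, N., Haeupler, B.: Deterministic algorithms for the Lov\'asz local lemma. SIAM Journal on Computing 42-6, pp. 2132--2155 (2013)

\bibitem{csanky}
Csanky, L.: Fast parallel matrix inversion algorithms. SIAM Journal on Computing 5-4, pp. 618--623 (1976)

\bibitem{el}
Erd\H{o}s, P., Lov\'asz, L.: Problems and results on 3-chromatic hypergraphs and some related questions. Infinite and Finite Sets, pp. 609--627 (1975)

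\bibitem{ej}
Ezeunala, E., Jiang, H.: Kadison--Singer in deterministic polynomial time. arXiv:2609.17266 (2026)

\bibitem{gst}
Gebauer, H., Szab\'o, T., Tardos, G.: The local lemma is asymptotically tight for SAT. Journal of the ACM 63-5 (2016)

\bibitem{gh}
Giliberti, J., Harris, D.G.: Improved parallel derandomization via finite automata with applications. European Symposium on Algorithms (ESA) (2025). arXiv:2411.18028

\bibitem{hh}
Haeupler, B., Harris, D.G.: Parallel algorithms and concentration bounds for the Lov\'asz Local Lemma via witness DAGs. ACM Transactions on Algorithms 13-4, Article 53 (2017)

\bibitem{harris18}
Harris, D.G.: Deterministic parallel algorithms for fooling polylogarithmic juntas and the Lov\'asz Local Lemma. ACM Transactions on Algorithms 14-4 (2018). arXiv:1610.03383

\bibitem{harris23}
Harris, D.G.: Deterministic algorithms for the Lov\'asz Local Lemma: simpler, more general, and more parallel. Random Structures \& Algorithms 63-3 (2023). arXiv:1909.08065

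\bibitem{hsv}
Harvey, N.J.A., Srivastava, P., Vondr\'ak, J.: Computing the independence polynomial: from the tree threshold down to the roots. arXiv:1608.02282 (2016)

\bibitem{jss}
Jadbabaie, A., Saberi, A., Sra, S.: Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time. arXiv:2609.23855 (2026)

\bibitem{kat2}
Kathuria, T.: A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison--Singer conjecture. arXiv:2609.18913 (2026)

\bibitem{kat3}
Kathuria, T.: A walk from free probability to matrix discrepancy III: higher rank Kadison--Singer and spectrally thin trees. arXiv:2609.21279 (2026)

\bibitem{lrr}
Levy, A., Ramadas, H., Rothvoss, T.: Deterministic discrepancy minimization via the multiplicative weight update method. Integer Programming and Combinatorial Optimization (IPCO), pp. 380--391 (2017)

\bibitem{lm}
Lovett, S., Meka, R.: Constructive discrepancy minimization by walking on the edges. SIAM Journal on Computing 44-5, pp. 1573--1582 (2015)

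\bibitem{luby}
Luby, M.: A simple parallel algorithm for the maximal independent set problem. SIAM Journal on Computing 15-4, pp. 1036--1053 (1986)

\bibitem{mishra}
Mishra, O.S., Tsintsilidas, D.: Feasible proofs of the Lov\'asz Local Lemma. arXiv:2612.04782 (2026)

\bibitem{mt}
Moser, R., Tardos, G.: A constructive proof of the general Lov\'asz Local Lemma. Journal of the ACM 57-2, Article 11 (2010)

\bibitem{sivakumar}
Sivakumar, D.: Algorithmic derandomization via complexity theory. Proceedings of the 34th ACM Symposium on Theory of Computing (STOC), pp. 619--626 (2002)

\end{thebibliography}
\end{document}
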